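\documentclass[11pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}
\newcommand{\bb}{\mathfrak b}
\newcommand{\dd}{\mathfrak d}
\newcommand{\nn}{\mathfrak n}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Exponentially small eigenvalues of Dolbeault Laplacians]{The limiting distribution of the exponentially small eigenvalues of Dolbeault Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a holomorphic line bundle with an arbitrary smooth metric over a projective, or more generally Moishezon, manifold. We prove that the exponential rates of the small eigenvalues of the Dolbeault Laplacians of high powers of $L$ have a limiting distribution, in every dimension and every form degree. This settles a conjecture of Berman for such manifolds. For ample $L$ it refines his asymptotics of the analytic torsion, which concern one alternating sum of first moments.
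\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setup}

Let $X$ be a compact connected complex manifold of dimension $n$ with a Hermitian metric $h_X$. Let $L\to X$ be a holomorphic line bundle with a smooth metric $e^{-\phi}$, whose curvature form is $dd^c\phi=\frac{i}{2\pi}\partial\db\phi$. No sign or non-degeneracy of the curvature is assumed. We write $\Delta_k^{0,q}$ for the Dolbeault Laplacian on $(0,q)$-forms with values in the tensor power $kL$, and put
\[
N_q(k,t):=\#\{\text{eigenvalues of }\Delta_k^{0,q}\text{ in }[0,e^{-kt}]\},\qquad t>0.
\]
Fix $\epsilon_0\in\,]0,1/2[$ and call an eigenvalue \emph{small} if it is at most $k^{1-\epsilon_0}$. By Demailly's work \cite{d}, in the form given in \cite[Proposition 2.3]{b}, there are $m_qk^n+o(k^n)$ small eigenvalues, where
\[
m_q:=\frac{(-1)^q}{n!}\int_{X(q)}(dd^c\phi)^n
\]
and $X(q)$ is the set where the curvature is non-degenerate of index $q$. Their exponential rates, which measure tunneling in the Dolbeault complex, are recorded by
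\[
\nu_q^{(k)}:=k^{-n}\sum_{\lambda\ne0\text{ small}}\delta_{-k^{-1}\log\lambda}.
\]
For ample $L$, the main theorem of Berman \cite{b} on the analytic torsion says that
\begin{equation}\label{eq:berman}
\sum_q(-1)^qq\int t\,d\nu_q^{(k)}(t)\longrightarrow\mathcal E(P\phi,\phi),
\end{equation}
where $\mathcal E$ is the Monge--Amp\`ere energy and $P\phi$ the plurisubharmonic (psh) envelope. He conjectured \cite[Section 3.3]{b} that each $\nu_q^{(k)}$ converges weakly to a measure depending only on the metric on $L$.

The previous results on this convergence that we know of are in dimension one and concern the trivial bundle. Sj\"ostrand and Vogel \cite{sv} treated a model weight on a torus. Hitrik, Sj\"ostrand and Vogel \cite{hsv} treated compact Riemann surfaces on which the curvature vanishes transversally, and described the limit by a double obstacle problem. In higher dimensions Finski \cite{f} found the logarithmic distribution of the small eigenvalues for a different class of operators, namely Toeplitz operators.

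\subsection{Statement of the main results}

\begin{thm}\label{thm:main}
Let $X$ be projective, or more generally Moishezon, and let $L$, $\phi$, $h_X$ be arbitrary. For every $q$ there is a non-increasing function $n_q$ on $]0,\infty[$, independent of $h_X$, such that
\[
\lim_{k\to\infty}k^{-n}N_q(k,t)=n_q(t)
\]
at every point where $n_q$ is continuous. Moreover $\nu_q^{(k)}$ converges, against compactly supported continuous functions on $\R$, to the measure $\nu_q:=-dn_q$ carried by $]0,\infty[$.
\end{thm}

In the setting of \eqref{eq:berman} we obtain all moments in each degree separately.

\begin{cor}\label{cor:ample}
Let $L$ be ample and let $\phi_0$ be any positively curved weight on $L$. Then $\nu_q$ is supported in $[0,\osc(\phi-\phi_0)]$, and $\int f\,d\nu_q^{(k)}\to\int f\,d\nu_q$ for every continuous $f$. In particular each zeta-regularized determinant satisfies
\[
\lim_{k\to\infty}k^{-n-1}\log\det\Delta_k^{0,q}=-\int t\,d\nu_q(t).
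\]
\end{cor}

That no mass accumulates at $t=0$ follows from the next, more elementary, result. It was proved for $q=0$ in \cite[Proposition 3.1]{b}, where the case $q>0$ was left as a question.

\begin{thm}\label{thm:mass}
On every compact complex manifold, $\lim_{t\to0^+}\liminf_{k}k^{-n}N_q(k,t)=m_q$.
\end{thm}

To prove Theorem \ref{thm:main} we show that the limit along an ultrafilter does not depend on the ultrafilter. We enlarge the class of weights to finite complexes of weights on $\C^n$. The main step, Proposition \ref{prop:kill}, says that every asymptotic Dolbeault class can be killed by attaching a complex which is independent of $k$ and satisfies a vanishing theorem along \emph{all} ultrafilters. It rests on the action of the complex Heisenberg group. Since there are only $O(k^n)$ small eigenvalues, a class which cannot be killed would produce a Gaussian one, and Gaussian classes are governed by de Rham cohomology, which does not depend on $k$.

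Several ideas are borrowed. Our complexes are a finite model for the sheaves on $\C^n\times\R$ of Tamarkin \cite{t} and D'Agnolo--Kashiwara \cite{dk}. Reading exponentially small eigenvalues as bars of a persistence module follows Le Peutrec--Nier--Viterbo \cite{lnv}. Lemma \ref{lem:hankel} adapts Joseph's proof of Bernstein's inequality \cite[Chapter 9]{c}. The use of a sup-convolution together with Alexandrov's theorem comes from the theory of viscosity solutions \cite{cil}.

\section{Proofs of the main results}

We use two standard spectral facts. The first is Demailly's estimate (\cite{d}, \cite[Section 3.2]{mm}). Let $W$ be $X$ or a smoothly bounded open subset, and let $c$ be a constant. With Dirichlet conditions on $W$,
\begin{equation}\label{eq:dem}
\#\{\text{eigenvalues of }\Delta_k^{0,q}\text{ in }[0,c]\}\le\frac{k^n}{n!}\int_{W\cap X(q)}|(dd^c\phi)^n|+o(k^n).
\end{equation}
The second is that $N_q$ counts $h^q(X,kL)$ together with non-zero singular values of $\db$ in degrees $q-1$ and $q$. By the min-max principle, if $N_q'$ corresponds to other metrics $(\phi',h_X')$, then
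\begin{equation}\label{eq:compare}
N_q'\big(k,t+\osc(\phi-\phi')+O(1/k)\big)\le N_q(k,t).
\end{equation}

\subsection{Weighted complexes}

Let $Y$ be a compact complex manifold with a line bundle $L$, or $\C^n$ with the trivial bundle. Weights denoted by $\psi$ are normalized so that the pointwise norm on $kL$ is $|f|e^{-k\psi}$. Thus $\phi$ corresponds to $\psi=\phi/2$.

A \emph{weighted complex} on $Y$ is a finite-dimensional cochain complex $(C,\delta)$ over $\C$ with a homogeneous basis $(e_i)$ and smooth weights $\psi_i$, such that $e_j$ occurs in $\delta e_i$ only if $\psi_i\le\psi_j$ on $Y$. A \emph{morphism} is a chain map whose matrix has the same property. None of these data depend on $k$. Sums, shifts of degree and cones are defined as usual, and $C(t)$ is obtained by adding $t$ to all the weights.

For $z\in Y$ (with $L$ trivialized at $z$) let $C_{z,t}$ be the subcomplex spanned by the $e_i$ with $\psi_i(z)>t$. The \emph{support} of $C$ is the closure of the set of $z$ for which some $C_{z,t}$ is not acyclic. We call $C$ \emph{proper} if it is acyclic and has compact support. The basic example is the \emph{lens} $[\psi_0,\psi_1]$, where $\psi_0\le\psi_1$ with equality outside a compact set. It has generators $e_0,e_1$ in degrees $-1,0$, and $\delta e_0=e_1$.

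Fix a non-principal ultrafilter $\U$ on the positive integers, and put $\ord c:=\lim_\U k^{-1}\log|c_k|$. Assertions involving $k$ are meant for all $k$ in some set of $\U$. A \emph{family} $w$ assigns to each $k$ an arbitrary indexed collection of smooth $C\otimes kL$-valued $(0,*)$-forms, its \emph{members}, all supported in one compact set. Its \emph{birth time} is
\[
\bb(w):=\sup_{m\ge0}\ \ord\ \sup|\partial^mw_i|e^{-k\psi_i}.
\]
Here $\partial^m$ stands for all covariant derivatives of order $m$, and the inner supremum runs over members, components and points. We only consider families with $\bb(w)<\infty$. Put $D=\db+\delta$, with the usual sign rule. We say that $w$ \emph{belongs to} $C$ if $\bb(w)<0$, and that it is \emph{exact in} $C$ if $w=Du$ with $u$ belonging to $C$. Let $H^q(C)=H^q_\U(C)$ be the $D$-cohomology, in total degree $q$, of the one-member families belonging to $C$. Cones give long exact sequences.

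\begin{lem}\label{lem:local}
Let $C$ be proper.

(i) Given $\eta>0$ and a neighborhood $W$ of the support, there are differential operators $\Psi,h$ of order zero, independent of $k$ and raising $\bb$ by at most $\eta$, such that $1-\Psi=Dh+hD$ and $\Psi$ has compact support in $W$.

(ii) If $\eta\ge0$ and all the maps $H^*(C_{z,t})\to H^*(C_{z,t-\eta})$ vanish, then multiplication by $e^{-(n+1)\eta k}$ annihilates $H^*(C)$.
\end{lem}

\begin{proof}
A filtered acyclic complex is a direct sum of two-term complexes. So if the hypothesis of (ii) holds at $z$, there is a contraction $h_z$ of $C$ lowering the weights at $z$ by at most $\eta$. Near $z$ it lowers them by at most any given $\eta'>\eta$. Glue these contractions to $h_0=\sum\chi_zh_z$, with a locally finite family of cut-off functions. Then
\[
\Psi_0:=1-Dh_0-h_0D=1-\sum\chi_z-\sum\db\chi_z\wedge h_z.
\]
Put $\Psi=\Psi_0^{n+1}$ and $h=h_0(1+\Psi_0+\dots+\Psi_0^n)$. They raise $\bb$ by at most $(n+1)\eta'$, and $\Psi=0$ wherever $\sum\chi_z=1$. For (ii) take $\sum\chi_z=1$ everywhere, and recall that belonging to $C$ is a strict inequality. For (i) use only points outside the support, where $\eta'$ can be arbitrarily small.
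\end{proof}

Thus $H^*(C)$ depends only on the weights near the support. It is also enough to specify the weights there, since replacing each $\psi_i$ by $\chi\psi_i+(1-\chi)\psi$, for one cut-off $\chi$ and one weight $\psi$, does not enlarge the support. In particular we may regard a proper complex on $\C^n$ as one on a large flat torus, without changing the weights on a given closed ball $B$ whose interior contains the support.

On a compact $Y$ consider $\square=DD^*+D^*D$ for the weighted $L^2$-norms. As $\delta$ is bounded uniformly in $k$, \eqref{eq:dem} shows that $\square$ has at most $Ak^n$ eigenvalues $\le1$, for some $A=A(C)$. As $C$ is acyclic, all eigenvalues are at least $e^{-O(k)}$. For a cocycle $w$ let $\|w\|_D$ be the smallest norm of a $D$-primitive.

\begin{lem}\label{lem:hodge}
Let $C$ be proper and let $w$ be a family of cocycles supported in $B$ (take $B=Y$ if $Y$ is compact).

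(i) $w$ is exact in $C(t)$ if and only if $\bb(w)<t$ and $\ord\sup\|w\|_D<t$.

(ii) Given $\eta>0$ there are spaces $V_k$ of cocycles supported in $B$, independent of $w$ and of dimension at most $Ak^n$, such that $w=w'+Du$, where the members of $w'$ lie in $V_k$, $u$ is supported in $B$ and $\bb(u)\le\bb(w)+\eta$.
\end{lem}

\begin{proof}
After conjugation by the weights, every derivative of the coefficients of the elliptic operator $D+D^*$ is polynomially bounded in $k$. So the elliptic estimates hold with polynomial constants. Hence the minimal primitive $u$ of $w$ satisfies $\bb(u)=\max(\bb(w),\ord\sup\|u\|)$, and the spectral projection $1_{[0,1]}(\square)$ does not raise $\bb$. This proves both claims on a compact $Y$. On $\C^n$, work on the torus and return to $B$ by means of the identity $w=\Psi w+Dhw$.
\end{proof}

Given Hermitian norms $|\cdot|_0\le|\cdot|_1\le e^{O(k)}|\cdot|_0$ on a sequence of spaces of dimension at most $Ak^n$, we call
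\[
\mathcal M=\{v:\ord|v|_0<0\}\big/\{v:\ord|v|_1<0\}
\]
a \emph{finite module}. Its \emph{length} is $\ell(\mathcal M):=\lim_\U k^{-n-1}\sum\log\mu_j$, where the $\mu_j$ are the singular values of $|\cdot|_1$ relative to $|\cdot|_0$. We only consider maps $f:\mathcal M\to\mathcal M'$ induced by sequences of linear maps. The kernel of $f$ is the finite module obtained by replacing $|v|_0^2$ with $|v|_0^2+|fv|_1^2$. The image is described by the quotient norm for $(v,v')\mapsto fv+v'$, with $|v|_0^2+|v'|_1^2$ on the source. Two norms defining the same set $\{\ord|v|<0\}$ agree up to $e^{o(k)}$. Hence the identity $\det(1+f^*f)=\det(1+ff^*)$ shows that \emph{length is additive in exact sequences}. The kernel of multiplication by $e^{-\eta k}$ on $\mathcal M$ has length at most $A\eta$.

By the last lemma and its proof, $H^q(C)$ is the finite module defined by $\|\cdot\|$ and $\|\cdot\|_D$ on the $q$-cocycles in the range of $1_{[0,1]}(\square)$. We denote its length by $\ell^q(C)$.

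For the lens $[\psi-T,\psi]$ on $X$, with $\psi=\phi/2$ and $T>0$, we have $\square=\Delta_k+e^{-2kT}$. Counting dimensions in each eigenspace, which is an acyclic complex, we see that the non-zero singular values of $D$ in degree $q-1$ are $(\lambda+e^{-2kT})^{1/2}$, with $\lambda$ running through the spectrum of $\Delta_k^{0,q}$. Therefore
\begin{equation}\label{eq:length}
\ell^q([\psi-T,\psi])=\frac12\lim_\U\int_0^{2T}k^{-n}N_q(k,t)\,dt.
\end{equation}
Our goal is to show that this number does not depend on $\U$.

\begin{lem}\label{lem:psh}
A lens $[\psi_0,\psi_1]$ on $\C^n$ with psh weights has cohomology only in degree $0$. If $\psi_1=|z|^2/2$ and $\psi_0$ is strictly psh, every class is represented by $\chi f\,e_1\pm f\,\db\chi\,e_0$, where $f$ is entire, $\ord\|fe^{-k\psi_1}\|_{L^2}<0$, and $\chi$ is a fixed cut-off equal to $1$ near the support.
\end{lem}

\begin{proof}
The cohomology is that of the forms belonging to $\psi_1$ modulo those belonging to $\psi_0$. Let $g$ represent a class. On a large ball, solve $\db g'=\db g$ with the weight $\psi_0$. In positive degree, then solve $\db u=g-g'$ with the weight $\psi_1$. H\"ormander's theorem \cite[Section 4.4]{h} gives $L^2$-bounds uniform in $k$, and interior elliptic estimates for the minimal solutions bound the derivatives. Cutting off $u$ where $\psi_0=\psi_1$ shows that the class vanishes. For the last claim solve for $g'$ on $\C^n$ and take $f=g-g'$.
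\end{proof}

\subsection{Extensions and de Rham cocycles}

Until the end of Section \ref{sec:fock} we work on $\C^n$. Let $\mathcal D^{\le p}$ be the class of proper complexes $G$ such that $H^j_{\mathcal V}(G)=0$ for all $j>p$ and \emph{all} non-principal ultrafilters $\mathcal V$. A \emph{$p$-extension} is a morphism $C\to C'$ of proper complexes whose cone lies in $\mathcal D^{\le p}$. Compositions of $p$-extensions are $p$-extensions. So is the push-out $C''\to\Cone(C\to C'\oplus C'')$ of a $p$-extension along any morphism $C\to C''$. Hence finitely many families, each exact in some $p$-extension, are exact in a common one.

We will use the following \emph{capping} construction. Let $f:G\to C$ be a morphism with $C$ proper, and let $h_C$ be a contraction of the underlying complex of $C$. Let $G'$ be $G$ with weights lowered on a compact set, so that the new weight of each basis vector $e$ with $f(e)\neq0$ lies below all weights of $C$. Then $\widehat G=\Cone(G'\to G)$ is proper, and $(f,\pm h_Cf)$ is a morphism $\widehat G\to C$.

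We will also use \emph{echelon bases}. If each coordinate of $\C^N$ is given a real level, then any subspace has a basis $(\beta_\nu)$ with the following properties. The coefficient of $\beta_\nu$ in a vector of the subspace is one of the coordinates of that vector, say of level $t_\nu$, and $\beta_\nu$ involves only coordinates of level $\ge t_\nu$.

\begin{lem}\label{lem:crude}
A family of $q$-cocycles belonging to a proper complex $C$ is exact in a $(q-1+n)$-extension.
\end{lem}

\begin{proof}
The component $w_j$ of lowest form degree $j$ satisfies $\delta w_j=0$. Near a point $z$, expand it in an echelon basis of $\ker\delta$ for the levels $\psi_i(z)$. Since $\bb(w)<0$, a fine partition of unity gives a finite sum $w_j=\sum f_\nu\beta_\nu$. Here $\beta_\nu\in\ker\delta$ has degree $q-j$, and the scalar family $f_\nu$ belongs to a weight $\psi_\nu$ lying below the weights of all $e_i$ occurring in $\beta_\nu$. Away from the support of $f_\nu$ we may take $\psi_\nu$ below all weights of $C$. Cap the morphisms $\beta_\nu$ and pass to the cone of their sum. There $w$ is cohomologous to a family of form degrees $>j$. After $n+1$ steps $w$ is exact. All the new generators have degree $\le q-1$, so the cone of the resulting morphism has no cohomology above degree $q-1+n$.
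\end{proof}

Let $Q$ be a holomorphic polynomial and put $\varphi_i=\psi_i-\re Q$. A \emph{$Q$-form} is a family $\alpha$ of $C$-valued differential forms, of all bidegrees, with $\bb(e^{kQ}\alpha)<0$. The $Q$-forms are a complex for $\nabla=d+\delta$, and $\pi(\alpha):=e^{kQ}\alpha^{0,*}$ is a chain map to the families belonging to $C$. We call a $Q$-form \emph{constant} if it is a single form, independent of $k$, whose $i$-th component has compact support in $\{\varphi_i>0\}$. A constant form is a $Q$-form for every ultrafilter.

\begin{lem}\label{lem:derham}
Let $C$ be proper.

(i) Every $\nabla$-closed $Q$-form of degree $q$ becomes $\nabla$-exact in a $(q-1)$-extension.

(ii) A constant $Q$-form which is $\nabla$ of a $Q$-form is $\nabla$ of a constant one.
\end{lem}

\begin{proof}
We use the de Rham theorem in Whitney's form \cite{w}. Take finitely many points $a_j$ and smooth functions $\rho_j$ supported in $B(a_j,r)$, with sum $1$ on a large ball $B'$. Let $\Sigma$ be the full simplex with vertices $a_j$. Let $\mathsf I\alpha$ be the cochain on $\Sigma$ obtained by integrating $\alpha$ over affine simplices, and let $\mathsf Wc=\sum c(\sigma)\vartheta_\sigma$, where
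\[
\vartheta_{j_0\dots j_m}=m!\sum_l(-1)^l\rho_{j_l}\,d\rho_{j_0}\wedge\dots\wedge\widehat{d\rho_{j_l}}\wedge\dots\wedge d\rho_{j_m}.
\]
Over $B'$ both are chain maps, and $1-\mathsf{WI}=dh+hd$. Here $h\alpha$ is the signed sum of the products of $\vartheta_\sigma$ with the fiber integral of $\alpha$ over the cone with vertex $z$ and base $\sigma$. So $h$ is bounded in each $C^m$-norm, and $h\alpha(z)$ depends only on $\alpha$ in $B(z,r)$.

(i) Let $\bb(e^{kQ}\alpha)\le-4\epsilon<0$, let $B$ be a ball containing a neighborhood of the support of $\alpha$, and put $t_*=\max_i\max_B\varphi_i$. Choose smooth psh functions $\theta_0\le\theta_1$, equal outside a compact set, with $\theta_1\ge0$, and such that $\theta_1=0$ and $\theta_0\le\min_i\varphi_i-t_*$ near $B$. Take $B'$ much larger than $B$ and this compact set. Take $r$ so small that the $\varphi_i$ vary by at most $\epsilon$ over distances $10r$ near $B$.

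Call $\sigma$ \emph{small} if its diameter is at most $4r$. Give the coordinate $(i,\sigma)$ of $C\otimes C^*(\Sigma)$ the level $t_{i,\sigma}$ equal to the value of $\varphi_i$ at a vertex if $\sigma$ is small and contained in $B$, and to $t_*$ otherwise. Then $\ord(\mathsf I\alpha)_{i,\sigma}\le t_{i,\sigma}-3\epsilon$. Take an echelon basis of the space of $q$-cocycles vanishing on the small simplices not contained in $B$. It gives $\mathsf I\alpha=\sum c_\nu\beta_\nu$ with $\ord c_\nu\le t_\nu-3\epsilon$.

Choose smooth $\kappa_j\ge0$, vanishing on $B(a_j,r)$ and very large outside $B(a_j,2r)$, with rapid growth at infinity. Put $\kappa_\sigma=\sum_{j\in\sigma}\kappa_j$. Let $G_\nu$ be the chain complex of $\Sigma$, with $\sigma$ in degree $-\dim\sigma$ and of weight
\[
\re Q+t_\nu-2\epsilon+\theta_1-\kappa_\sigma.
\]
Define $G_\nu'$ in the same way with $\theta_0$. The function $\kappa_\sigma$ is very large at $z$ unless $\sigma$ is small and close to $z$. Hence $\beta_\nu$ is a morphism $G_\nu[-q]\to C$, and $G_\nu'$ caps it.

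For $z\in B'$ some $\kappa_j(z)$ vanishes, and joining with $a_j$ contracts $\Sigma$ without changing the weights at $z$. So the augmentation from $\widehat G_\nu$ to the psh lens with weights $\re Q+t_\nu-2\epsilon+\theta_{0,1}$ has a cone with empty support. By Lemmas \ref{lem:local} and \ref{lem:psh}, $\widehat G_\nu\in\mathcal D^{\le0}$.

With suitable signs, $\vartheta=\sum\pm\vartheta_\sigma\otimes\sigma$ is $\nabla$-closed on $B'$. Let $\chi$ be a cut-off supported in $B'$, equal to $1$ near $B$ and wherever $\theta_0\neq\theta_1$. Since $\kappa_\sigma=0$ on the support of $\vartheta_\sigma$, the pair $c_\nu(\chi\vartheta,\pm d\chi\wedge\vartheta)$ is a closed $Q$-form in $\widehat G_\nu$. The images of these forms in $C$ add up to $\mathsf{WI}\alpha=\alpha-\nabla h\alpha$, and $h\alpha$ is a $Q$-form. So $\alpha$ is exact in $\Cone(\bigoplus\widehat G_\nu[-q]\to C)$, which is a $(q-1)$-extension.

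(ii) Let $\beta=\nabla\alpha$. Choose $\epsilon,B,r$ as above, with moreover $\varphi_i\ge4\epsilon$ on the support of $\beta_i$, and restrict all cochains to small simplices. Let $E$ be the span of the coordinates with $\sigma\subset B$ and $t_{i,\sigma}\ge2\epsilon$. The other coordinates of $\mathsf I\alpha$ tend to zero. So $\mathsf I\beta$ lies in the closure of the image of $E$ under the differential. As $E$ is finite-dimensional, $\mathsf I\beta$ is the differential of some $c\in E$. Then $\beta=\nabla(\mathsf Wc+h\beta)$, and this primitive is constant.
\end{proof}

\subsection{Gaussian cocycles}

Fix a proper complex $C$ and an integer $p$. The \emph{death time} of a family $w$ of cocycles is
\[
\dd(w):=\inf\{t>\bb(w):\ w\text{ is exact in }C'(t)\text{ for some $p$-extension }C\to C'\}.
\]
It is less than $+\infty$, since $C$ is acyclic. The following is the analytic core of the paper.

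\begin{prop}\label{prop:gauss}
Suppose that a family $v$ of $q$-cocycles satisfies $\bb(v)<\dd(v)$. Then there are a family $w$ of $q$-cocycles and a holomorphic polynomial $Q$ of degree at most two such that
\[
\bb(w)<\dd(w),\qquad\dd\Big(\frac{\partial w}{\partial z_j}-k\frac{\partial Q}{\partial z_j}w\Big)<\dd(w)\quad(1\le j\le n).
\]
\end{prop}

For $g=(a,\xi)\in\C^n\times\C^n$ put $U_gw(z)=e^{k\xi\cdot(z-a/2)}w(z-a)$. These operators commute with $D$, and
\[
U_gU_{g'}=e^{k\omega(g,g')}U_{g+g'},\qquad\omega(g,g')=\tfrac12(\xi\cdot a'-\xi'\cdot a).
\]
We write $\Omega(g,g')=\re\omega(g,g')=\langle Jg,g'\rangle$, where $\langle\cdot,\cdot\rangle$ is the real Euclidean product on $\C^{2n}$ and $J$ is antisymmetric and invertible.

\begin{lem}\label{lem:death}
For families of cocycles supported in a fixed ball the following hold.

(a) The death time of a finite union of families is the maximum of their death times. If the members of $w'$ are linear combinations or integrals of members of $w$, with coefficients of total mass at most $c_k$, then $\dd(w')\le\dd(w)+\ord c$.

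(b) There is a constant $R$ such that $\bb(U_gw)\le\bb(w)+R|g|$ and $\dd(U_gw)\le\dd(w)+R|g|$ for $|g|\le1$.

(c) If $K$ is compact and $\varphi$ is continuous, then the family $(e^{-k\varphi(g)}U_gw)_{g\in K}$ has death time $\sup_K(\dd(U_gw)-\varphi(g))$.

(d) $\dd(\partial w/\partial\bar z_j)\le\bb(w)$.
\end{lem}

\begin{proof}
Part (a) follows from the existence of common extensions and Lemma \ref{lem:hodge}(i). For (d), note that $\partial w/\partial\bar z_j$ is $D$ of the contraction of $w$ with $\partial/\partial\bar z_j$.

For (b), let $C^g$ be $C$ with the weights $\psi_i(z-a)+\re\,\xi\cdot(z-a/2)$. For every ultrafilter, $U_g$ identifies the families belonging to $C$ with those belonging to $C^g$. Hence $C\mapsto C^g$ preserves $p$-extensions. On a large ball the weights of $C^g$ are at most $\psi_i+R|g|$, which gives the first inequality. Choose a smooth $\theta\ge0$, vanishing near the support of $C$, such that they are at most $\psi_i+R|g|+\theta$ everywhere. Let $C^+$ have the latter weights. The cone of $C(R|g|)\to C^+$ has empty support, so this map is a $p$-extension. If $w$ is exact in $C'(t)$, then $U_gw$ is exact in $C'^g(t)$. Pushing out $C^g\to C'^g$ along $C^g\to C^+$ gives the second inequality. Note that $R$ does not depend on $C'$.

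For (c), if $U_gw$ is exact in $C'(t)$, then so is the family $(U_hU_gw)_{|h|\le\eta}$ for small $\eta$. Cover $K$ by finitely many such balls and use (a).
\end{proof}

We need a lower bound for the rank of certain matrices. Given an integer $N\ge1$, let $\varsigma=(2\pi/kN)^{1/2}$. Let $\Gamma$ be the set of points $(\varsigma m,i\varsigma m')\in\C^{2n}$, where $m,m'\in\Z^n$ have entries of modulus at most $3N$. The form $\omega$ is purely imaginary on $\Gamma$.

\begin{lem}\label{lem:hankel}
Let $K(y,x)=e^{k\omega(y,x)}f(x+y)$ for $x,y\in\Gamma$, where $f$ is any function with $f(0)\ne0$. If $K$ is within operator norm $\eta$ of a matrix of rank $r$, and $2\eta|\Gamma|^2<|f(0)|$, then $r\ge N^n$.
\end{lem}

\begin{proof}
Let $\Gamma_0$ and $\Gamma_1$ be the subsets where the entries lie in $[0,N-1]$ and $[-2N,2N]$ respectively. For $c\in\Gamma_0$ consider the matrix
\[
T_c(y,x)=e^{k\omega(y,c)}K(y+c,x)=e^{k\omega(c,x)}K(y,x+c),\qquad y\in\Gamma_0,\ x\in\Gamma_1.
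\]
By the first expression its rows are within $\eta$ of a space of dimension $\le r$ independent of $c$. By the second, the same is true of its columns. So the $T_c$ are within Hilbert--Schmidt distance $2\eta|\Gamma|^{1/2}$ of one space of dimension $\le r^2$. On the other hand, orthogonality of characters gives, for $c'\in\Gamma_0$,
\[
N^{-2n}\sum_{y\in\Gamma_0}e^{-k\omega(y,c')}T_c(y,-y-c')=e^{-k\omega(c,c')}f(c-c')\,N^{-2n}\sum_{y\in\Gamma_0}e^{2k\omega(y,c-c')}=f(0)\delta_{cc'}.
\]
Thus $f(0)$ times the identity matrix of size $N^{2n}$ differs from a matrix of rank $\le r^2$ by at most $2\eta|\Gamma|^{1/2}$ in each entry. Hence $r^2\ge N^{2n}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gauss}]
After multiplying by a scalar we may assume that $\dd(v)=0$ and $\bb(v)=-4c_0<0$. By Lemma \ref{lem:death}(b), the function $\Theta(g)=\dd(U_gv)$ is Lipschitz for $|g|\le1/2$. For a large constant $M$ and $|g|\le1/M$, put
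\[
\Phi(g)=\max_{|y|\le1/4}\big(\Theta(y)+\Omega(y,g)-M|y-g|^2\big),
\]
and choose a maximizer $y=g+h(g)$. Then $h(g)=O(1/M)$, and
\begin{equation}\label{eq:touch}
\dd(U_hU_gv)\le\Phi(g)+M|h|^2\quad\text{for }|h|\le1/8,\text{ with equality at }h=h(g).
\end{equation}
In Steps 1 and 2 the relevant translations have size $O(1/M)$, and the normalizing scalars have order $O(1/M)$. We fix $M$ so large that their total effect on birth times is less than $c_0$.

\emph{Step 1. The image of $g\mapsto h(g)$ has Hausdorff dimension at most $2n$.}

Put $\tilde h(g)=(4M-J)^{-1}(2M-J)h(g)$. Suppose that the points $h_i=\tilde h(g_i)$, $1\le i\le m$, are $\epsilon$-separated, with $\epsilon$ small. It suffices to prove that $m=O(\epsilon^{-2n})$.

Let $u_i$ be a scalar multiple of $U_eU_{g_i}v$, where $e=h(g_i)-h_i$. Since $(2M-J)e=2Mh_i$, for the right scalar \eqref{eq:touch} becomes
\begin{equation}\label{eq:gap}
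\dd(U_hu_i)\le2M|h|^2-M|h-h_i|^2\quad\text{for }|h|\le1/16,\text{ with equality at }h=h_i.
\end{equation}
Let $\theta>0$ be small, independently of $\epsilon$. By Lemmas \ref{lem:death}(c) and \ref{lem:hodge}(i), there is one $p$-extension $C'$ whose norm $\|\cdot\|_D$ satisfies
\begin{equation}\label{eq:uniform}
k^{-1}\log\|U_hu_i\|_D\le2M|h|^2-M|h-h_i|^2+\theta^2\epsilon^2
\end{equation}
for all $i$, all $|h|\le1/16$ and all members. We have $\bb(U_{h_i}u_i)<0$. So the equality in \eqref{eq:gap} provides a member, for which we now write $u_i$, with $k^{-1}\log\|U_{h_i}u_i\|_D\ge2M|h_i|^2-\theta^2\epsilon^2$. Choose a linear functional $\lambda_i$ on cocycles, bounded by $\|\cdot\|_D$ and norming $U_{h_i}u_i$.

Take $N=\lfloor\theta^2\epsilon^2k\rfloor$, so that $\Gamma$ has diameter $O(\theta\epsilon)$. For $x,y\in\Gamma$ put
\[
\lambda_{i,y}=e^{-2Mk|h_i|^2-4Mk\langle h_i,y\rangle}\lambda_i\circ U_{h_i+y},\qquad u_{j,x}=e^{-k\omega(h_j,x)-4Mk\langle h_j,x\rangle}U_xu_j.
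\]
Consider the matrix $K$ with blocks $K_{ij}(y,x)=\lambda_{i,y}(u_{j,x})$. Its size is polynomial in $k$, and it has three properties.

First, $K_{ii}(y,x)=e^{k\omega(y,x)}f_i(x+y)$ for some function $f_i$ with $|f_i(0)|\ge e^{-k\theta^2\epsilon^2}$.

Second, the blocks off the diagonal are small. With $h=h_i+y-h_j$, \eqref{eq:uniform} gives
\[
k^{-1}\log|K_{ij}(y,x)|\le\Omega(h,x)+4M\langle h,x\rangle+2M(|x|^2+|y|^2)-M|h+x|^2+\theta^2\epsilon^2.
\]
For $i\ne j$ and $\theta$ small this is at most $-M\epsilon^2/10$.

Third, $K$ differs from a matrix of rank $\le Ak^n$ by entries at most $e^{-c_0k}$, where $A=A(C)$. Indeed, write $u_{j,x}=w'+Du'$ by Lemma \ref{lem:hodge}(ii), applied to $C$ and not to $C'$. The forms $w'$ lie in $V_k$, while $|\lambda_i(U_hDu')|$ is at most a constant times $\|U_hu'\|$.

Hence the block diagonal part of $K$ has at most $Ak^n$ singular values above $e^{-kM\epsilon^2/20}$. Some $K_{ii}$ then has at most $Ak^n/m$ of them. Lemma \ref{lem:hankel} gives $Ak^n/m\ge N^n$, that is, $m\le2A(\theta\epsilon)^{-2n}$.

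\emph{Step 2. A real Heisenberg subgroup along which the death time has an affine majorant.}

The function $\Phi+M|g|^2$ is convex. By Alexandrov's theorem \cite{aa}, at almost every $g$ the function $\Phi$ has a second order Taylor expansion, with symmetric Hessian $H$, and its gradient is differentiable with derivative $H$. Wherever the gradient exists,
\[
h(g)=(2M+J)^{-1}(\operatorname{grad}\Phi(g)-Jg).
\]
The set where $h(\cdot)$ is differentiable is a countable union of sets on which it is Lipschitz. The area formula on coordinate slices of dimension $2n+1$, together with Step 1, shows that its derivative has rank at most $2n$ almost everywhere. Fix a point $g$ with all these properties, and let $y=g+h(g)$.

The space $\Lambda=\ker(H-J)$ has real dimension at least $2n$, and $\langle Hh,h'\rangle=\Omega(h,h')$ for $h\in\Lambda$ and all $h'$. On $\Lambda$ this form is both symmetric and antisymmetric, hence zero. So $\Lambda$ is Lagrangian for $\Omega$. Let $B$ map $\Lambda$ to a Lagrangian complement, with $\Omega(h,Bh')=-\langle h,h'\rangle$. The graph $S$ of $\eta B$ is Lagrangian, and
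\[
\langle H(h+\eta Bh),h+\eta Bh\rangle=(-2\eta+O(\eta^2))|h|^2.
\]
So $H$ is negative definite on $S$ for small $\eta>0$. After a small perturbation of the Lagrangian $S$, the form $\operatorname{Im}\omega$ is non-degenerate on it, since this is a non-trivial real algebraic condition. Then $S$ has a basis $p_j,p_j'$ with $\omega(p_j,p_l')=\frac i2\delta_{jl}$ and $\omega(p_j,p_l)=\omega(p_j',p_l')=0$. It is also a complex basis of $\C^{2n}$, and the $p_j-ip_j'$ span a complex Lagrangian subspace. Moving everything by a generic element of $Sp(2n,\C)$ close to the identity, we may assume that this subspace is a graph over the $a$-plane.

The inequality $\Theta(y+h)+\Omega(y+h,g+h)-M|y-g|^2\le\Phi(g+h)$ is an equality at $h=0$. So for a scalar multiple $u$ of $U_yv$ and some real linear form $\lambda$ on $S$,
\begin{equation}\label{eq:flat}
\dd(u)=0,\qquad\bb(u)\le-3c_0,\qquad\dd(U_hu)\le\lambda(h)\quad\text{for small }h\in S.
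\end{equation}

\emph{Step 3. Gaussian projection.}

Write $h=\sum s_jp_j+s_{n+j}p_j'$ with $s\in\C^{2n}$, and extend $\lambda$ complex linearly. For small $r$ and large $\Xi$, put
\[
F(s)=e^{-k\sum s_l^2/4-k\lambda(h)}U_hu,\qquad w_x=\int_{[-r,r]^{2n}}e^{ikx\cdot s}F(s)\,ds,\qquad x\in[-\Xi,\Xi]^{2n}.
\]
The family $(w_x)_x$ has birth time $\le-2c_0$. By \eqref{eq:flat} and Lemma \ref{lem:death}, its death time is $\le0$. We claim that it equals $0$.

Up to a power of $k$ and a constant, $\int w_x\,dx$ equals
\[
\int_{[-r,r]^{2n}}F(s)\prod_l\frac{\sin k\Xi s_l}{\pi s_l}\,ds.
\]
In one variable at a time, split the sine into $e^{\pm ik\Xi s_l}$, and apply the Cauchy--Pompeiu formula on the rectangles with base $[-r,r]$ and height $\pm\eta$. The residues give $F(0)=u$. The vertical sides contribute terms with $\dd\le-r^2/4+O(\eta)$, and the horizontal sides terms with $\dd\le O(\eta)-\Xi\eta$. The derivative $\partial F/\partial\bar s_l$ is a combination of the $\partial F/\partial\bar z_j$, so by Lemma \ref{lem:death}(d) the area integrals have $\dd\le-c_0$. For $\eta$ small and $\Xi$ large all these bounds are negative. As $\dd(u)=0$, the claim follows.

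For $g=(a,\xi)$ let $A_g=\xi\cdot z-k^{-1}a\cdot\partial_z$, and put $\mathcal A_j=A_{p_j-ip_j'}$. Differentiating the commutation rule gives, modulo $\bar z$-derivatives,
\[
k\mathcal A_jU_hu\equiv\Big(\frac{\partial}{\partial s_j}-i\frac{\partial}{\partial s_{n+j}}-\frac k2(s_j-is_{n+j})\Big)U_hu\qquad(s\text{ real}).
\]
When we integrate by parts in the definition of $w_x$, the derivative of the Gaussian cancels the last term. The boundary terms have $\dd\le-r^2/4$, and the $\bar z$-derivatives have $\dd\le-2c_0$. So there are affine functions $\mu_j(x)$ such that the families $((\mathcal A_j-\mu_j(x))w_x)_x$ have $\dd\le-r^2/4$.

By the graph condition, a fixed invertible matrix transforms the operators $\mathcal A_j-\mu_j(x)$ into $k^{-1}\partial/\partial z_j-\partial Q_0/\partial z_j-\xi_j(x)$, where $Q_0$ is a holomorphic quadratic form and $\xi$ is affine. Divide $[-\Xi,\Xi]^{2n}$ into cubes on which $\xi$ varies by at most $\eta'$. For one of them, with center $x_0$, the corresponding subfamily still has death time $0$. With $x$ in this cube put
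\[
w=\big(e^{-k(\xi(x)-\xi(x_0))\cdot z}w_x\big)_x,\qquad Q=Q_0+\xi(x_0)\cdot z.
\]
By Lemma \ref{lem:death}(b) and (c), these factors change birth and death times by $O(\eta')$. Taking $\eta'$ much smaller than $r^2$ finishes the proof.
\end{proof}

\subsection{Changing the ultrafilter}

We can now remove the loss of $n$ degrees in Lemma \ref{lem:crude}.

\begin{prop}\label{prop:kill}
A family of $q$-cocycles belonging to a proper complex on $\C^n$ is exact in a $(q-1)$-extension.
\end{prop}

\begin{proof}
Let $P(m)$ be the statement, for all complexes and all $q$, with $q-1+m$ in place of $q-1$. Lemma \ref{lem:crude} is $P(n)$. Assume $P(m+1)$ for some $m\ge0$, and define $\dd$ using $p=q-1+m$.

If $P(m)$ fails for $v$, then $\bb(v)<0\le\dd(v)$. Take $w$ and $Q$ from Proposition \ref{prop:gauss}. After multiplying by a scalar, we may assume that $\bb(w)<0<\dd(w)$ and that the families $(\partial/\partial z_j-k\,\partial Q/\partial z_j)w$ have negative death times. So the latter are exact in a common $p$-extension. In it we can complete $e^{-kQ}w$ to a $Q$-form $\alpha$ such that $\pi(\alpha)=w$ and $\nabla\alpha$ has holomorphic degree $\ge2$.

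Suppose that $\nabla\alpha$ has holomorphic degree $\ge l$, where $l\ge2$. The coefficients of the $dz_I$, $|I|=l$, in $e^{kQ}\nabla\alpha$ are $D$-cocycles of degree $q+1-l\le q-1$. By $P(m+1)$ they are exact in a further $p$-extension. There we can correct $\alpha$ so that $\nabla\alpha$ has holomorphic degree $\ge l+1$. Eventually $\nabla\alpha=0$. By Lemma \ref{lem:derham}(i), $\alpha$, and hence $w=\pi(\alpha)$, is exact in a $p$-extension. This contradicts $\dd(w)>0$.
\end{proof}

\begin{prop}\label{prop:transfer}
Let $\beta$ be a constant $\nabla$-closed $Q$-form of degree $q$ in a proper complex $C$. If $\pi(\beta)$ vanishes in $H^q_\U(C)$, then it vanishes in $H^q_{\mathcal V}(C)$ for every non-principal ultrafilter $\mathcal V$.
\end{prop}

\begin{proof}
Along $\U$, the form $\beta$ is cohomologous to a $Q$-form of holomorphic degree $\ge1$. The leading coefficients of the latter, multiplied by $e^{kQ}$, are $D$-cocycles of degree $q-1$. By Proposition \ref{prop:kill} they are exact in a $(q-2)$-extension. Continuing through the holomorphic degrees, we find a $(q-2)$-extension $C\to C'$ in which $\beta$ is $\nabla$-exact along $\U$. By Lemma \ref{lem:derham}(ii) it has a constant primitive there, so $\pi(\beta)=0$ in $H^q_{\mathcal V}(C')$. But $H^q_{\mathcal V}(C)\to H^q_{\mathcal V}(C')$ is injective, because $H^{q-1}_{\mathcal V}$ of the cone vanishes.
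\end{proof}

\subsection{Fock complexes}\label{sec:fock}

A lens $[\psi_0,\psi_1]$ on $\C^n$ is a \emph{Fock lens} if, near its support, $\psi_1=M|z-z_0|^2+c$ with $M>0$, and $\psi_0$ is strictly psh.

\begin{prop}\label{prop:fock}
Let $F$ be a Fock lens and $F\to C$ a morphism to a proper complex. The length of the image of $H^0(F)\to H^0(C)$ does not depend on $\U$.
\end{prop}

\begin{proof}
We may assume that $\psi_1=|z|^2/2$ near the support. On entire functions use the norm $\|f\|^2=(k/\pi)^n\int|f|^2e^{-k|z|^2}$. The operators $W_a=U_{(a,\bar a)}$ are unitary, and the coherent states $\gamma_x=W_x1=e^{k(\bar x\cdot z-|x|^2/2)}$ satisfy
\begin{equation}\label{eq:coherent}
(k/\pi)^n\int\langle f,\gamma_x\rangle\gamma_x\,dx=f,\qquad(k/\pi)^n\int e^{-k|a|^2/2}W_af\,da=\langle f,\gamma_0\rangle\gamma_0.
\end{equation}
Let $j(f)$ be the image in $C$ of the cocycle of Lemma \ref{lem:psh}. Put $p(f)=\|j(f)\|_D$ and $\nn(f)=\max(\ord\|f\|,\ord p(f))$. By Lemmas \ref{lem:hodge} and \ref{lem:psh}, the image in question is $\{\ord\|f\|<0\}/\{\nn(f)<0\}$.

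For small $a$, the cocycles $W_aj(f)$ and $j(W_af)$ differ only through the choice of cut-off. Their difference is $D$ of a form with birth time $\le\ord\|f\|$. Applying $W_a$ to a primitive of $j(f)$, we get, for some $R$ and all small $r$,
\begin{equation}\label{eq:lip}
\nn\Big(\int W_af\,d\mu_k(a)\Big)\le\nn(f)+Rr
\end{equation}
whenever the $\mu_k$ are measures of bounded mass supported in $\{|a|\le r\}$.

We have $p(f)\le e^{O(k)}\|1_Bf\|$ for a fixed ball $B$, so $p^2$ is a compact Hermitian form. For $s>0$ let $\Pi_s$ be its spectral projection for the eigenvalues $>e^{2ks}$. By \eqref{eq:coherent}, the required length is
\begin{equation}\label{eq:trace}
\int_0^\infty\lim_\U k^{-n}\operatorname{Tr}\Pi_s\,ds=\pi^{-n}\int_0^\infty\lim_\U\int_{\C^n}\|\Pi_s\gamma_x\|^2\,dx\,ds.
\end{equation}
Since $\|\Pi_s\gamma_x\|\le p(\gamma_x)$, the part of the inner integral outside a large ball tends to zero. Define
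\[
\tau(x)=\inf\{s>0:\ \gamma_x=f+f'\text{ with }\nn(f)<s\text{ and }\ord\|f'\|<0\}.
\]
This function is bounded and compactly supported, and it is upper semicontinuous by \eqref{eq:lip}. Let $x_k\to x$ along $\U$.

If $\tau(x)<s$, apply $W_{x_k-x}$ to a decomposition of $\gamma_x$. Since $\|\Pi_sf\|\le e^{-ks}p(f)$, we get $\|\Pi_s\gamma_{x_k}\|\to0$.

If $\tau(x)>s$, then $\|\Pi_s\gamma_{x_k}\|\to1$. Otherwise $f=(1-\Pi_s)\gamma_{x_k}$ satisfies $\nn(f)\le s$, and $\langle f,\gamma_{x_k}\rangle=\|f\|^2$ is bounded below. By \eqref{eq:coherent},
\[
(k/\pi)^n\int_{|a|\le r}e^{-k|a|^2/2}W_xW_aW_{-x_k}f\,da=\langle f,\gamma_{x_k}\rangle\gamma_x+O(e^{-kr^2/4})
\]
in norm. The operator in the integrand is $W_{a+x-x_k}$ times a phase. So \eqref{eq:lip} gives $\tau(x)\le s+2Rr$, which is false for small $r$.

By compactness these two limits are uniform on compact subsets of $\{\tau<s\}$ and of $\{\tau>s\}$. Hence the inner limit in \eqref{eq:trace} is the volume of $\{\tau>s\}$ for all but countably many $s$, and the length equals $\pi^{-n}\int\tau\,dx$.

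It remains to see that $\tau$ does not depend on $\U$. The condition in its definition says exactly that $j(e^{-ks}\gamma_x)$ vanishes in $H^0(\Cone(F(-s)\to C))$. This class is $\pi(\beta)$, where $Q=\bar x\cdot z-|x|^2/2-s$ and $\beta$ is the image of the constant closed $Q$-form $\chi e_1\pm d\chi\,e_0$. So Proposition \ref{prop:transfer} applies.
\end{proof}

A \emph{Fock complex} is a weighted complex filtered by subcomplexes, spanned by basis vectors, whose successive quotients are Fock lenses up to shifts of degree.

\begin{cor}\label{cor:fock}
The lengths $\ell^q(C)$ of a Fock complex do not depend on $\U$. Neither do the lengths of the images of the maps induced by a morphism of Fock complexes.
\end{cor}

\begin{proof}
Each step of the filtration is the cone of a morphism from a shifted Fock lens $F$ to the previous step. Now $F$ has cohomology in one degree only, and Proposition \ref{prop:fock} applies both to this morphism and to the identity of $F$. So the first claim follows by induction from the long exact sequence. The cone of a morphism of Fock complexes is a Fock complex, and the lengths of the terms of a finite exact sequence determine those of the images.
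\end{proof}

\subsection{Proof of Theorem \ref{thm:mass}}

The upper bound is \eqref{eq:dem}. Around each point of $X(q)$ choose coordinates and a frame in which $\phi=\sum\mu_j|z_j|^2+O(|z|^3)$, with $\mu_j<0$ exactly for $j\le q$. We make these choices locally uniformly. Fix $\eta>0$. Finitely many rounds of Vitali's packing procedure give a $c>0$ with the following property. For all small $r$ there are finitely many disjoint coordinate polydiscs, with radii in $[cr,r]$ and centers in a fixed compact subset of $X(q)$, which carry all but $\eta$ of the integral $m_q$.

Shrink the polydiscs by the factor $1-\eta$. Change $h_X$, and change $\phi$ by $O(r^3)$, so that on each of them $h_X$ is Euclidean and $\phi=\sum\mu_j|z_j|^2$. On such a polydisc, of radius $\varrho$, the forms
\[
\bar z_1^{\alpha_1}\cdots\bar z_q^{\alpha_q}z_{q+1}^{\alpha_{q+1}}\cdots z_n^{\alpha_n}\,e^{k\sum_{j\le q}\mu_j|z_j|^2}d\bar z_1\wedge\dots\wedge d\bar z_q,\qquad\alpha_j\le(1-\eta)k|\mu_j|\varrho^2,
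\]
are annihilated by $\db$ and $\db^*$. Their squared pointwise norm is $|z^\alpha|^2e^{-k\sum|\mu_j||z_j|^2}$. Multiply them by a torus-invariant cut-off which varies only very close to the boundary. They remain orthogonal, and on their span the Rayleigh quotient is at most $e^{-c'r^2k}$ for large $k$, with $c'>0$ independent of $r$. Their total number is at least $(m_q-O(\eta)-O(r))k^n$. By min-max and \eqref{eq:compare}, this is a lower bound for $N_q(k,t)$ whenever $0<t<c'r^2-O(r^3)$ and $k$ is large. Take first $\eta$ and then $r$ small. \qed

\subsection{Proof of Theorem \ref{thm:main}}

Put $\psi=\phi/2$ and fix $T>0$. We show that \eqref{eq:length} does not depend on $\U$.

Choose a modification $\widetilde X\to X$ with $\widetilde X$ projective, a non-zero meromorphic section of the pull-back of $L$, and algebraically independent rational functions $z_1,\dots,z_n$. Choose an effective ample divisor $\{s=0\}$ on whose complement $X_0$ the modification is an isomorphism, the section is a holomorphic frame, and $z=(z_1,\dots,z_n)$ is a local biholomorphism to $\C^n$. We regard $X_0$ as an open subset of $X$, and weights on $X_0$ as functions.

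\emph{Step 1. Removing a neighborhood of the divisor.}

Let $[\psi_0,\psi_1]$ be a lens on $X$ with $\psi_1-\psi_0\le T$, supported in a smoothly bounded open set $W$. We claim that
\begin{equation}\label{eq:morse}
\sum_j\ell^j([\psi_0,\psi_1])\le C_nT\int_W\big(|(dd^c\psi_0)^n|+|(dd^c\psi_1)^n|\big).
\end{equation}
Let $\chi_1\in C_c^\infty(W)$ equal $1$ near the support, and let $h$ send $e_1$ to $(1-\chi_1)e_0$. Then $h$ and $1-Dh-hD$ are uniformly bounded operators of order zero, and the latter is supported in $\supp\chi_1$. So on the range of $1_{[0,1/k]}(\square)$, the norm is bounded by a constant times the norm over $\supp\chi_1$. Multiplication by a larger cut-off therefore embeds this range in a space of forms compactly supported in $W$, on which the Rayleigh quotient of the Dolbeault Laplacian is bounded. Now \eqref{eq:dem} bounds its dimension. All eigenvalues of $\square$ are at least $e^{-2kT}$, and those in $[1/k,1]$ do not contribute to the length. This proves \eqref{eq:morse}.

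Let $u=\log|s|^2\le0$, for a metric whose curvature $\theta$ is a K\"ahler form on $\widetilde X$. Put $\chi=\chi_0(\epsilon u)$, where $0\le\chi_0\le1$, $\chi_0=0$ on $]-\infty,-2]$ and $\chi_0=1$ on $[-1,\infty[$. Then $\chi\in C_c^\infty(X_0)$, and
\[
|(dd^c(\psi-T\chi))^n|\le C\big(\theta^n+\epsilon^2|\chi_0''(\epsilon u)|\,du\wedge d^cu\wedge\theta^{n-1}\big).
\]
The last term has integral $O(\epsilon)$. To see this, apply Stokes' theorem to $dd^cg(\epsilon u)\wedge\theta^{n-1}$, where $g$ vanishes near $-\infty$, has bounded derivative and satisfies $g''\ge|\chi_0''|$. The lens $[\psi-T,\psi-T\chi]$ is supported in a neighborhood of $X\setminus X_0$ whose $\theta^n$-volume tends to zero with $\epsilon$. By \eqref{eq:morse}, its lengths tend to zero uniformly in $\U$. By the long exact sequence of the triple $\psi-T\le\psi-T\chi\le\psi$, it suffices to treat
\[
C=[\psi_0,\psi_1],\qquad\psi_0=\psi-T\chi,\quad\psi_1=\psi.
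\]

\emph{Step 2. Approximation by a Fock complex.}

Give $X_0$ the flat metric induced by $z$, with distance $\rho$. Let $K\subset X_0$ be a smoothly bounded compact neighborhood of $\supp\chi$. Choose $r$ so small that $K$ contains the $10r$-neighborhood of $\supp\chi$, and that $z$ maps every $10r$-ball centered in $K$ isometrically onto a Euclidean ball. Let $\kappa$ be smooth and non-decreasing, with $\kappa(\rho)=\rho^2$ for $\rho\le2r$ and $\kappa$ constant for $\rho\ge3r$. Let $0\le\zeta\le1$ be a cut-off equal to $1$ for $\rho\le r/2$ and to $0$ for $\rho\ge r$. For $x$ near $K$ and $a\in K$, with $\rho=\rho(x,a)$, put
\[
f^1(x,a)=\psi(a)+M\kappa(\rho),\qquad f^0(x,a)=f^1(x,a)-T\chi(a)\zeta(\rho).
\]
Fix a small $\eta>0$. For $M$ large, both functions are strictly convex in each variable where $\rho\le2r$, and $f^i(x,a)\ge\psi_i(x)-\eta$. Also $f^i(x,x)=\psi_i(x)$.

Triangulate $K$ and choose a point $a_\sigma$ in each simplex. Let $C^i$ be the simplicial cochain complex with the weights
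\begin{equation}\label{eq:weights}
f^i(\cdot,a_\sigma)+(1+\dim\sigma)\eta.
\end{equation}
If the mesh is so small that $f^i(x,\cdot)$ varies by at most $\eta$ on each simplex, these weights increase from faces to cofaces, as required. The cone $C^\sharp$ of $C^0\to C^1$ is proper, and the constant cochain defines a morphism $C\to C^\sharp$.

The cone of this morphism satisfies the hypothesis of Lemma \ref{lem:local}(ii) with $O(\eta)$ in place of $\eta$, where the constant depends only on $n$. It is enough to check this at points $x$ within distance $r$ of $\supp\chi$. Let $K^i_t$ be the subcomplex of simplices whose weight in $C^i$ at $x$ is at most $t$. Let $P_t^i$ be a point if $t\ge\psi_i(x)$, and empty otherwise. The map $C_{x,t}\to C^\sharp_{x,t}$ is induced by the collapse of pairs $(K^0_t,K^1_t)\to(P_t^0,P_t^1)$. For $t\ge\frac32Mr^2$ we have $K^0_t=K^1_t$ and $P^0_t=P^1_t$. For $t\le2Mr^2$ we have
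\[
K^i_t\subset\{f^i(x,\cdot)\le t\}\subset K^i_{t+(2n+2)\eta}.
\]
The middle set is convex. It is empty for $t<\psi_i(x)-\eta$ and non-empty for $t\ge\psi_i(x)$. So each collapse $K^i_t\to P_t^i$ is a homotopy equivalence up to shifts of $t$ by $O(\eta)$, which proves the assertion.

Thus the kernel and cokernel of $H^q(C)\to H^q(C^\sharp)$ are annihilated by $e^{-\eta'k}$, with $\eta'=O(\eta)$. The module $e^{-\eta'k}H^q(C^\sharp)$ lies between the images of $e^{-\eta'k}H^q(C)$ and of $H^q(C)$. Hence
\begin{equation}\label{eq:approx}
0\le\ell^q(C)-\ell\big(e^{-\eta'k}H^q(C^\sharp)\big)\le2A(C)\eta'.
\end{equation}

Now $H^*(C^\sharp)$ is the cohomology of a sum over $\sigma$ of quotients, namely the forms belonging to the weight \eqref{eq:weights} with $i=1$ modulo those with $i=0$. The summand of $\sigma$ depends only on the $2r$-ball around $a_\sigma$. Transplant each summand to $\C^n$ by $z$. This is compatible with the differentials. It identifies $H^*(C^\sharp)$, as a finite module, with the cohomology of the complex on $\C^n$ defined by the same formulas, with $\rho=|z-z(a_\sigma)|$ and with $\kappa(\rho)$ replaced by $\rho^2$. Here the weights are specified on a large ball, and the mesh is also taken small enough for them to increase from faces to cofaces there.

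Filtering by simplices shows that the transplanted complex is a Fock complex. The module in \eqref{eq:approx} is the image of the map induced by $C^\sharp(-\eta')\to C^\sharp$. By Corollary \ref{cor:fock} its length is independent of $\U$. Letting $\eta\to0$, so is $\ell^q(C)$.

\emph{Step 3. Conclusion.}

By \eqref{eq:length}, the bounded sequence $\int_0^{2T}k^{-n}N_q(k,t)\,dt$ has the same limit along all non-principal ultrafilters. So it converges, for every $T$. These integrals are concave functions of the upper limit. Hence their derivatives converge wherever the limit function is differentiable. This is the first assertion, and independence of $h_X$ follows from \eqref{eq:compare}. At a continuity point $t>0$ of $n_q$,
\[
\nu_q^{(k)}(]-\infty,t[)=m_q-k^{-n}N_q(k,t)+o(1)\longrightarrow m_q-n_q(t).
\]
The measure $\nu_q^{(k)}$ is supported in $[-k^{-1}\log k,\infty[$, and $n_q(0^+)=m_q$ by Theorem \ref{thm:mass}. This gives the convergence of the measures. \qed

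\subsection{Proof of Corollary \ref{cor:ample}}

For the weight $\phi_0$ and large $k$, all non-zero eigenvalues are at least a constant times $k$ \cite[Theorem 1]{bv}. By the min-max comparison behind \eqref{eq:compare}, the non-zero eigenvalues for $\phi$ are at least $e^{-k\osc(\phi-\phi_0)}$ for large $k$. So the $\nu_q^{(k)}$ are supported in $[-k^{-1}\log k,\osc(\phi-\phi_0)]$, and Theorem \ref{thm:main} applies to every continuous function. Finally, by \cite[Proposition 2.4]{b}, $\log\det\Delta_k^{0,q}$ differs by $O(k^{n+\epsilon_0})$ from the sum of the logarithms of the small non-zero eigenvalues. That sum is $-k^{n+1}\int t\,d\nu_q^{(k)}$. \qed

\section{Further remarks and outlook}

\subsection{Comparison with Witten Laplacians}

For the Witten Laplacian, the exponential rates are given by the lengths of the bars in the persistent cohomology of the potential \cite{lnv}. They are topological, and this explains why they do not oscillate with $k$. The complex of $Q$-forms used above is a Witten complex for the potentials $\psi_i-\re Q$. Thus Proposition \ref{prop:kill} reduces tunneling for the Dolbeault complex to tunneling for such Witten complexes, provided that one allows all quadratic $Q$ and passes repeatedly to cones.

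\subsection{What remains open}

The Moishezon hypothesis was used only to find global coordinates and a frame outside a divisor, which are needed for the Heisenberg action. We do not know whether Theorem \ref{thm:main} holds on every compact complex manifold, the generality in which \cite{b} is set. For non-ample $L$ we have not excluded that part of the mass of $\nu_q^{(k)}$ escapes to $+\infty$. Finally, the proof yields no closed formula for $\nu_q$. It would be interesting to find a higher-dimensional counterpart of the obstacle problem of \cite{hsv}.

\end{document}
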